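\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\TT}{\mathbf T}
\newcommand{\OO}{\mathscr O}
\newcommand{\DD}{\mathcal D}
\newcommand{\hh}{\mathsf h}
\newcommand{\ee}{\mathsf e}
\newcommand{\kk}{\mathsf k}
\newcommand{\NN}{\mathsf N}
\newcommand{\DDT}{\mathsf{DT}}
\newcommand{\PPT}{\mathsf{PT}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\nil}{\mathrm{nil}}
\newcommand{\mv}{\mathrm{mv}}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Chow}{Chow}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ext}{Ext}
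\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\res}{res}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}

\title{The DT/PT correspondence in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Donaldson--Thomas invariants, stable pairs, Chow variety, positive characteristic.}
\subjclass[2020]{Primary 14N35; Secondary 14C05, 14G17.}

\begin{document}

\begin{abstract}
We prove the DT/PT correspondence for every smooth projective threefold over any field, and for families of threefolds, possibly of mixed characteristic. It is an identity of twisted virtual structure sheaves on the Chow variety, with no assumption on the curves or on the canonical bundle. We deduce a closed formula for the contribution of smooth curves. We also show that the local correspondence defined by Behrend functions can fail if the threefold is not Calabi--Yau.
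\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
Let $Y$ be a smooth projective threefold with canonical bundle $K$. Curves of class $\beta$ in $Y$ can be counted using the Hilbert scheme \cite{Thomas}, or using stable pairs $(F,s)$, where $F$ is a pure one-dimensional sheaf and $s$ is a section with finite cokernel \cite{PT}. Both moduli spaces have virtual classes of dimension $-K\cdot\beta$. For a complex Calabi--Yau threefold, the resulting Donaldson--Thomas (DT) and Pandharipande--Thomas (PT) series satisfy
\begin{equation}\label{global}
\DDT_\beta(q)=\DDT_0(q)\cdot\PPT_\beta(q),\qquad \DDT_0(q)=\sum_{n\geq0}\deg[\Hilb^nY]^{\vir}q^n.
\end{equation}
This conjecture of \cite{PT} is a theorem of Bridgeland \cite{Bri} and Toda \cite{Toda1,Toda2}.

Ricolfi \cite{Ric} localized \eqref{global} on the Chow variety. Let $\DDT_C$ and $\PPT_C$ be the series obtained by integrating the Behrend functions \cite{Beh} over the fibres of the Hilbert--Chow morphisms at a curve $C$. He proved that
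\begin{equation}\label{local}
\DDT_C(q)=M(-q)^{\chi(Y)}\cdot\PPT_C(q)
\end{equation}
if $Y$ is Calabi--Yau and $C$ is smooth, where $M$ is the MacMahon function. Oberdieck \cite{Ob} treats all Cohen--Macaulay curves, and there are higher rank and motivic versions \cite{BR,DR}. In another direction, Nekrasov and Okounkov \cite{NO} conjectured a $K$-theoretic correspondence. Kuhn, Liu and Thimm proved it for toric threefolds, and developed wall-crossing for equivariant Calabi--Yau categories \cite{KLT1,KLT2}.

All these results are over $\C$. The proofs use either constructible functions, a method unavailable in positive characteristic \cite{JS}, or a torus scaling a volume form. Lifting does not settle the case of characteristic $p$, since even a Calabi--Yau threefold may fail to lift \cite{Hir}.

\subsection{Main result}
Let $R$ be a regular Noetherian domain of finite dimension, for instance a field or a discrete valuation ring. Let $Y$ be smooth and projective over $R$, with geometrically connected fibres of dimension three and relative canonical bundle $K$. Fix a very ample line bundle $\OO(1)$, an arbitrary line bundle $A$, and a degree $d\geq0$. We write $I_m$ and $P_m$ for the Hilbert scheme and the space of stable pairs with degree $d$ and Euler characteristic $m$, and
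\[
\hh\colon I_m\to\Chow_d,\qquad \hh\colon P_m\to\Chow_d
\]
for the Hilbert--Chow morphisms. Each space has a universal pair $\OO\to F$, a virtual structure sheaf $\OO^{\vir}$, and a line bundle
\[
\DD=\det R\pi_*(F\otimes A)^{-1},
\]
where $\pi$ is the projection along $Y$. The twist by $\DD$ plays the role of the square root of the virtual canonical bundle in \cite{NO}.

Let $G(-)$ be the Grothendieck group of coherent sheaves, tensored with $\Q$. In $G(\Chow_d)((q))$, define
\[
\widehat\DDT_d(q)=\sum_m\hh_*(\DD\cdot\OO^{\vir}_{I_m})\,q^m,\qquad
\widehat\PPT_d(q)=\sum_m\hh_*(\DD\cdot\OO^{\vir}_{P_m})\,q^m.
\]
For $d=0$ the coefficients lie in the ring $G(\Spec R)$.

\begin{theorem}\label{thm:main}
For all $R$, $Y$, $A$ and $d$ as above,
\[
\widehat\DDT_d(q)=\widehat\DDT_0(q)\cdot\widehat\PPT_d(q).
\]
\end{theorem}

\begin{corollary}\label{cor:cycles}
Let $Y$ be a smooth projective threefold over an algebraically closed field of any characteristic. In the rational Chow group of $\Chow_d$,
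\[
\sum_m\hh_*[I_m]^{\vir}q^m=\DDT_0(q)\cdot\sum_m\hh_*[P_m]^{\vir}q^m.
\]
In particular, \eqref{global} holds for all Calabi--Yau threefolds, liftable or not.
\end{corollary}

If $Y$ is a complex Calabi--Yau threefold and $[C]$ is an isolated point of the Chow variety, the part of this identity supported at $[C]$ is \eqref{local}, by \cite{Beh}. For curves that move, we compare classes on the Chow variety, and we do not reprove the pointwise statement \eqref{local}. Some change of formulation is necessary: Proposition \ref{prop:fail} shows that \eqref{local} fails for a reduced curve in a complex threefold that is not Calabi--Yau. The closed formula of \cite{Ric} for smooth curves does have a counterpart on every threefold, given in Corollary \ref{cor:smooth}. We do not evaluate $\DDT_0$ here, and we make no claim about torsion classes.

Several tools in the proof are borrowed. The stack of pairs is that of \cite{ST,Toda1}. Wall-crossing by flags and master spaces comes from \cite{Moc,NY}, and was applied to DT/PT in \cite{KLT1}. Our auxiliary virtual structure sheaves are Koszul classes as in \cite{PV,Chi}; they are a form of cosection localization \cite{KL}, and are modelled on the fourfold theory of \cite{OT}. The auxiliary spaces are not proper. The main new steps are Lemma \ref{lemma:vanish}, which allows us to integrate over them, and Proposition \ref{prop:wall}, which computes the contribution of a wall.

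\medskip
\noindent\emph{Conventions.}
Spaces are of finite type over $R$, and products and obstruction theories are relative to $R$. The map $\hh$ sends a sheaf to its Chow form, defined in families by \cite{KM}. It ignores zero-dimensional summands. The scheme structure on $\Chow_d$ is irrelevant for $G$. For a vector bundle $E$ we put $\ee(E)=\sum(-1)^i\bigwedge^iE^\vee$, so that
\begin{equation}\label{dual}
\ee(E)=(-1)^{\rk E}\det E^\vee\cdot\ee(E^\vee).
\end{equation}
An \emph{affine bundle} is a composition of torsors under vector bundles. We use two results of Thomason.
\begin{itemize}
\item[(T1)] Equivariant $G$-theory has localization sequences, and pullback along an affine bundle is an isomorphism \cite{Th1}. Hence forgetting a $\Gm$-action with standard character $t$ amounts to taking the quotient by $t-1$.
\item[(T2)] For a separated algebraic space with $\Gm$-action, pushforward from the fixed locus becomes an isomorphism after inverting the nonzero elements of $\Q[t^{\pm1}]$ \cite{Th2}.
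\end{itemize}

\section{The DT/PT correspondence}
In this section we reduce Theorem \ref{thm:main} to two statements, which are proved in Section \ref{sec:proofs}.

Let $\mathcal M_m$ be the stack of pairs $(F,s)$, where $F$ is a sheaf with $\chi(F(j))=dj+m$, not necessarily pure, and $s$ is a section with finite cokernel. It contains $I_m$ and $P_m$ as open substacks. The arithmetic genus of a curve of degree $d$ is bounded above, so $\mathcal M_m$ is of finite type, and empty for $m\ll0$. Its obstruction theory is not perfect, and we compensate for this by enlarging the stack.

\begin{definition}
Let $\mathcal N_m$ be the stack of triples $(F,s,\phi)$, where $(F,s)\in\mathcal M_m$ and $\phi\colon F\to F\otimes K$ satisfies $\phi s=0$. The torus $\TT=\Gm$ acts by scaling $\phi$.
\end{definition}

We view $(F,\phi)$ as a sheaf on the total space $X$ of $K$. Its support has finitely many points outside the zero section $Y\subset X$. The superscript ``nil'' denotes the closed locus where there are no such points, that is, where $\phi$ is nilpotent. The character $t$ of $\TT$ is normalized so that $\phi\colon F\to F\otimes Kt$ is invariant. Equivariant groups $G^{\TT}$ are always localized at the prime ideal $(t-1)$.

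Fix $m_0$, and choose $a$ such that $F(a)$ is globally generated with $H^1(F(a))=0$ for all pairs with $m\leq m_0$. Then $V=H^0(F(a))$ has dimension $N=N_m=m+ad$. Let $\mathcal F_m\to\mathcal N_m$ be the bundle of complete flags $V_\bullet$ in $V$, and let $T$ be its relative tangent bundle.

\begin{definition}
For $0\leq\ell\leq N$, the open substack $M_{m,\ell}\subset\mathcal F_m$ is defined by two conditions:
\begin{itemize}
\item[$(\mathrm G_\ell)$] $s$ and $V_\ell\otimes\OO(-a)$ generate $F$ as an $\OO_X$-module;
\item[$(\mathrm P_\ell)$] no nonzero element of $V_\ell$ has finite support.
\end{itemize}
\end{definition}

If $s$ is surjective or $F$ is pure, then $\phi=0$. So $M_{m,0}$ and $M_{m,N}$ are flag bundles over $I_m$ and $P_m$, respectively.

Suppose $B$ is a separated algebraic space with an equivariant map to $\mathcal N_m$, and $B^{\nil}$ is proper. The $\TT$-fixed locus lies in $B^{\nil}$, so (T2) gives a pushforward
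\[
\hh_*\colon G^{\TT}(B)\to G(\Chow_d)\otimes\Q(t).
\]
Classes supported on $B^{\nil}$ give functions with no pole at $t=1$.

\begin{theorem}\label{thm:pole}
Each $M_{m,\ell}$ is a separated algebraic space with proper nilpotent locus. For every $\alpha\in G^{\TT}(M_{m,\ell})$, the function $\hh_*(\ee(T)\cdot\alpha)$ has no pole at $t=1$.
\end{theorem}

By (T1), the value at $t=1$ depends only on the non-equivariant class of $\alpha$. We obtain a map
\[
\rho\colon G(M_{m,\ell})\to G(\Chow_d).
\]

\begin{theorem}\label{thm:wall}
There are classes $\OO^{\vir}\in G(\mathcal F_m)$, equal over $I_m$ and $P_m$ to the pullbacks of the usual virtual structure sheaves, such that the elements $z_{m,\ell}=\rho(\DD\cdot\OO^{\vir}|_{M_{m,\ell}})$ satisfy
\begin{equation}\label{recursion}
z_{m,\ell-1}-z_{m,\ell}=\sum_{k=1}^{N-\ell+1}\binom{N-\ell}{k-1}\,b_k\,z_{m-k,\ell-1},\qquad 1\leq\ell\leq N.
\end{equation}
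The coefficients $b_k\in G(\Spec R)$ depend only on $Y$, $A$, $\OO(a)$ and $k$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The pushforward of $\ee(T)$ along a flag bundle is $N!$. Therefore
\begin{equation}\label{ends}
z_{m,0}=N!\,\hh_*(\DD\cdot\OO^{\vir}_{I_m}),\qquad z_{m,N}=N!\,\hh_*(\DD\cdot\OO^{\vir}_{P_m}).
\end{equation}
Work modulo $q^{N_{m_0}+1}$. Put $\theta=q\,\partial_q$ and
\[
f_\ell=\sum_{N_m\geq\ell}\frac{z_{m,\ell}}{(N_m-\ell)!}\,q^{N_m},\qquad
\Phi=\exp\Big(\sum_{k\geq1}\frac{b_k}{k!}\,q^k\Big).
\]
After division by $(N-\ell)!$, the recursion \eqref{recursion} reads
\[
f_\ell=\big(\theta-\ell+1-\theta(\Phi)/\Phi\big)f_{\ell-1}.
\]
Hence $f_\ell/\Phi=\theta(\theta-1)\cdots(\theta-\ell+1)(f_0/\Phi)$. Take $\ell=N$. The series $f_N$ starts with $z_{m,N}q^N$, so $z_{m,N}$ is $N!$ times the coefficient of $q^N$ in $f_0/\Phi$. By \eqref{ends}, this says that
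\[
\widehat\PPT_d=\widehat\DDT_d/\Phi
\]
up to order $q^{m_0}$. For $d=0$ the same $a$ works to all orders, and $\widehat\PPT_0=1$. Thus $\Phi=\widehat\DDT_0$. Since $m_0$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cycles}]
The Riemann--Roch transformation commutes with $\hh_*$. It sends $\DD\cdot\OO^{\vir}$ to the virtual class plus terms of lower dimension; see \cite{FG}, where this is deduced from \cite[Ch.~18]{Ful} by an argument valid over any field. In particular $\widehat\DDT_0=\DDT_0$. Apply the transformation to Theorem \ref{thm:main}, and take the terms of dimension $-K\cdot\beta$ on each connected component of $\Chow_d$.
\end{proof}

\section{Proofs}\label{sec:proofs}

\subsection{The virtual structure sheaf}
Write $I=[\OO\to F]$, in degrees $0$ and $1$, and $\RHom=R\pi_*R\mathscr Hom$. Let $\mathcal Q_k$ be the stack of sheaves $Q$ of length $k$ on $Y$. It has an obstruction theory with tangent complex $\E_Q=\RHom(Q,Q)[1]$. By Serre duality, $\Spec\Sym h^2(\E_Q)$ is the stack of sheaves of length $k$ on $X$.

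\begin{lemma}\label{lemma:obs}
The stack $\mathcal M_m$ has an obstruction theory $\E^\vee\to\mathbb L_{\mathcal M_m}$, where $\E=\RHom(I,I)_0[1]$ has amplitude $[-1,2]$. Moreover $\mathcal N_m=\Spec\Sym h^2(\E)$.

Pull $\E$ back along the direct sum map $\mathcal M_{m-k}\times\mathcal Q_k\to\mathcal M_m$, and give $Q$ weight $1$. The weight zero part is the obstruction theory of the product. The remaining parts $\E^\pm$ have weight $\pm1$ and rank $\pm k$, and
\begin{equation}\label{dets}
\det\E^+\cong\det\pi_*Q,\qquad\det\E^-\cong\det\pi_*(Q\otimes K).
\end{equation}
\end{lemma}

\begin{proof}
We first show that $(F,s)\mapsto I$ is an \'etale map to the stack of perfect complexes with trivialized determinant; compare \cite[Thm.~2.7]{PT}. Let $J$ be a deformation of $I$, with trivialized determinant, over an Artin local ring. Outside a finite set $\Sigma$, the complex $I$ is the ideal of a Cohen--Macaulay curve, possibly empty. There the maximal minors of a two-term resolution give a canonical map $J\to\det J=\OO$.

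By local duality, $R\Gamma_\Sigma(F^\vee)$ and $R\Gamma_\Sigma(\OO)$ are concentrated in degree $3$. So $H^i_\Sigma(I^\vee)=0$ for $i\leq1$, and the same holds for $J^\vee$ by induction on the length. It follows that $J\to\OO$ extends uniquely across $\Sigma$, and that $\Ext^{<0}(J,\OO)=0$. The cone of this map restricts to $F$ on the closed fibre, so it is a flat sheaf with a section. This construction is inverse to the natural functor between the deformation groupoids, which proves \'etaleness.

The derived stack of perfect complexes exists over any ring \cite{TV}. So does the determinant morphism of \cite[\S3]{STV}, whose derivative is the trace. Its derived fibre gives the obstruction theory. Since $I$ has rank one, the trace splits in every characteristic.

The triangle $F[-1]\to I\to\OO$ shows that $\Ext^{<0}(I,I)$ and $\Ext^{<0}(I,I\otimes K)$ vanish. This gives the amplitude. The same triangle gives, over any base,
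\[
\Hom(I,I\otimes K)_0=\Hom(I,F\otimes K[-1])=\Hom(\coker s,F\otimes K).
\]
By Serre duality, this identifies $\Spec\Sym h^2(\E)$ with $\mathcal N_m$.

The direct sum map has the derived enhancement $(I',Q)\mapsto(I'\otimes\det Q)\oplus Q[-1]$. Its derivative is an isomorphism onto the weight zero part. The other parts are
\[
\E^+=\RHom(I',Q),\qquad \E^-=\RHom(Q,I')[2]=\RHom(I',Q\otimes K)^\vee[-1].
\]
Finally, for a vector bundle $E$ there is a canonical isomorphism
\[
\det\pi_*(E\otimes Q)\cong(\det\pi_*Q)^{\rk E}\otimes\mathrm{Nm}_Q(\det E),
\]
where $\mathrm{Nm}_Q$ is the norm defined by $Q$. To see this, trivialize $E$ near $\Supp Q$, locally on the base, and use the formula for the determinant of a matrix of commuting blocks. The isomorphism extends to bounded complexes of bundles. As $I'$ has rank one and trivial determinant, we get \eqref{dets}.
\end{proof}

We recall the Koszul construction of \cite{PV,Chi}. Let $E$ be a vector bundle on $B$, with a section $v$ and a cosection $\sigma$ such that $\sigma(v)=0$. For a coherent sheaf $\mathscr G$, the operator $\iota_v+\sigma\wedge$ is a differential on $\bigwedge E^\vee\otimes\mathscr G$. Taking even minus odd cohomology defines
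\[
\kk(E,v,\sigma)\colon G(B)\to G(\{v=\sigma=0\}).
\]
This commutes with proper pushforward, flat pullback, Gysin maps of regular embeddings, and external products over $R$. Indeed, in each case the relevant spectral sequence is $2$-periodic and has finitely many columns. Scaling $(v,\sigma)$ to zero shows that $\kk(E,v,\sigma)$ becomes multiplication by $\ee(E)$ if we forget supports.

We also need \emph{affine models}. Consider the quotient of a quasi-projective scheme by a linearized action of a split connected solvable group. Replace the group by its maximal torus $\mathbf G$, and apply Jouanolou's trick using semi-invariant homogeneous forms. The result is an affine bundle $[S/\mathbf G]$ over the quotient, with $S$ affine. This can be done equivariantly for an additional torus. It applies to all our flag stacks, because they are quotients of frame bundles by Borel subgroups.

Choose an affine model $[S/\mathbf G]$ of the flag bundle over $\mathcal M_m$. On it, vector bundles are projective objects. Hence the obstruction theory lifts equivariantly along the smooth map $S\to\mathcal M_m$, uniquely up to isomorphism. Embed $S$ equivariantly in a smooth affine scheme $U$, with ideal $\mathscr I$. The lifted theory is represented by a complex
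\[
T_U|_S\to E_1\xrightarrow{\ \delta\ }E_2
\]
and a surjection $E_1^\vee\to\mathscr I/\mathscr I^2$. After enlarging $U$, we may assume that $E_1$ and $E_2$ extend to $U$. Lift the surjection to an invariant section $v$ of $E_1$, and shrink $U$ so that $S=\{v=0\}$. Any invariant extension of $\delta$ satisfies $\delta v\in\mathscr I^2E_2$. Since the entries of $v$ generate $\mathscr I$, we can correct $\delta$, without changing it on $S$, so that $\delta v=0$.

Let $\mathcal U$ be the total space of $E_2^\vee$ over $U$, with tautological section $\phi$, and put $\sigma=\phi\circ\delta$. By Lemma \ref{lemma:obs}, the locus $\{v=\sigma=0\}$ is $S\times_{\mathcal M_m}\mathcal N_m$. Using (T1), we define
\begin{equation}\label{ovir}
\OO^{\vir}=(-1)^{\rk E_2}\det E_2\cdot\kk(E_1,v,\sigma)[\OO_{\mathcal U}]\in G(\mathcal F_m).
\end{equation}
Note that $v$ and $\sigma$ have different $\TT$-weights, so \eqref{ovir} does not come with a $\TT$-equivariant lift. The same definition applies to flag bundles over $\mathcal Q_k$ and over $\mathcal M_{m-k}\times\mathcal Q_k$.

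\begin{lemma}\label{lemma:indep}
The class \eqref{ovir} is independent of the choices and compatible with products. Over $I_m$ and $P_m$ it is the pullback of the usual virtual structure sheaf.
\end{lemma}

\begin{proof}
Deformation to the normal cone replaces $U$ by $C_{S/U}\subset E_1|_S$, and $v$ by the tautological section. This cone is pulled back from the intrinsic normal cone \cite{BF}, so it depends only on the three-term complex representing the obstruction theory.

Two such complexes of projectives become isomorphic after adding complexes of the form $E'\xrightarrow{1}E'$. In degrees $0,1$, this replaces the cone by its product with $E'$, and tensors the Koszul complex with a resolution of the zero section. In degrees $1,2$, it multiplies the Koszul class by $(-1)^{\rk E'}\det E'^\vee$, which the prefactor in \eqref{ovir} cancels. So the class does not depend on the complex.

The description by cones commutes with smooth pullback. Since two affine models are dominated by a third, the class does not depend on the model either. For products, use product charts. Over $I_m$ and $P_m$ we may take $E_2=0$, which gives the usual definition.
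\end{proof}

\subsection{The master space}
Fix $m$ and $1\leq\ell\leq N$. Let $\mathcal W\subset\mathcal F_m$ be defined by $(\mathrm G_\ell)$ and $(\mathrm P_{\ell-1})$. It contains $M_{m,\ell-1}$ and $M_{m,\ell}$ as open substacks. Put $L=V_\ell/V_{\ell-1}$, and let $W\to\mathcal W$ be the bundle of nonzero vectors $u\in L$, so that $\mathcal W=[W/\Gm]$. The \emph{master space}
\[
\mathbb M\subset\PP(L\oplus\OO)
\]
is the open substack obtained by adding to $W$ the section $u=0$ over $M_{m,\ell-1}$ and the section $u=\infty$ over $M_{m,\ell}$.

We will use the following observation twice. At a point of $\mathcal W$, let $g$ be an $\OO_X$-linear endomorphism of $F$ that kills $s$ and preserves the flag. Its image has finite length, so $g$ kills $V_{\ell-1}$ by $(\mathrm P_{\ell-1})$. If $g$ acts by zero on $L$, it kills $V_\ell$ for the same reason, and then $g=0$ by $(\mathrm G_\ell)$. Therefore
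\begin{equation}\label{endo}
g=0,\quad\text{or $g$ is a nonzero multiple of a projector }F=F'\oplus Q\to Q.
\end{equation}
In the second case $Q$ has finite length and $g$ acts nontrivially on $L$, and both $(\mathrm G_{\ell-1})$ and $(\mathrm P_\ell)$ fail. It follows that $\mathbb M$ has trivial stabilizer group schemes, so it is an algebraic space.

Let $Z\subset W$ be the $\Gm$-fixed locus. A fixed family is graded, and by $(\mathrm G_\ell)$ and $(\mathrm P_{\ell-1})$ it has only two weights. So it has the form $F'\oplus Q$, where $s$ and $V_{\ell-1}$ generate $F'$, the vector $u$ generates $Q$, and the flag is a shuffle of flags for the two summands. Hence
\begin{equation}\label{fixed}
Z=\coprod_{k\geq1}\ \binom{N-\ell}{k-1}\text{ copies of }M_{m-k,\ell-1}\times H_k.
\end{equation}
Here $H_k\to\Hilb^kX$ is the bundle of complete flags in $H^0(Q(a))$ starting with the line of the generator. We normalize the character $x$ of $\Gm$ so that $Q$ has weight $x$.

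\begin{lemma}\label{lemma:proper}
The space $\mathbb M$ is separated, and $\mathbb M^{\nil}$ is proper.
\end{lemma}

\begin{proof}
Let $D$ be a complete discrete valuation ring over $R$, with uniformizer $\varpi$. Take a point $(F,s,\phi,V_\bullet,u)$ of $\mathbb M$ over its fraction field, and view $F$ as a quasi-coherent sheaf on $Y_D$. We list the extensions of the underlying point of $\mathcal W$ to $D$. An extension is determined by a subsheaf of $F$, since flags extend uniquely.

Let $\Omega\subset V_\ell$ be the $D$-module of sections that lie in $\OO(a)\cdot s$ at the generic point of every curve in the closed fibre. As $\coker s$ has finite length, $\Omega$ spans $V_\ell$. An infinitely divisible element of $\Omega$ has finite support. So $\Omega'=\Omega\cap V_{\ell-1}$ has no nonzero divisible elements, and it is a lattice because $D$ is complete.

Write the lattices in $L$ as $L_j=\varpi^jL_0$. Those contained in $\Omega/\Omega'$ are the ones with $j\geq j_0$, for some $j_0\in\Z\cup\{-\infty\}$. For such $j$, let $\Omega_j\subset\Omega$ be the preimage of $L_j$. Let $F_j$ be the $\OO_X$-submodule of $F$ generated by $s$ and $\Omega_j$, and $F_\infty$ the one generated by $s$ and $\Omega'$. These sheaves are coherent on $Y_D$ if $\phi$ is nilpotent, and also if some extension exists. Assume we are in one of these cases.

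For any extension $\overline F$, condition $(\mathrm P_{\ell-1})$ on the closed fibre says that $H^0(\overline F(a))\cap V_{\ell-1}=\Omega'$. So $H^0(\overline F(a))\cap V_\ell=\Omega_j$ for some $j$, and $\overline F=F_j$ by $(\mathrm G_\ell)$. Conversely, each $F_j$ is an extension, and $H^0(F_j(a))\cap V_\ell=\Omega_j$ unless $j>j_0$ and $F_{j-1}=F_j$. Since $F_j=F_\infty+\varpi F_{j-1}$, Nakayama's lemma shows that $F_{j-1}=F_j$ if and only if $F_{j-1}=F_\infty$.

Let $j_1$ be the least $j\geq j_0$ with $F_j=F_\infty$, or $+\infty$ if there is none. We have $j_1>-\infty$, as $H^0(F_\infty(a))$ is finitely generated. Thus the extensions are indexed by the integers in $[j_0,j_1]$. The closed fibre of $F_j$ satisfies $(\mathrm P_\ell)$ exactly when $j=j_0$, and $(\mathrm G_{\ell-1})$ exactly when $j=j_1$.

Let $j_*\in\Z\cup\{\pm\infty\}$ be the valuation of $u$ with respect to $L_0$. If $j_*=+\infty$ then $j_1$ is finite, and if $j_*=-\infty$ then $j_0$ is finite. The extension $F_j$ gives a $D$-point of $\mathbb M$ exactly when $j=j_*$, or $j=j_1<j_*$, or $j=j_0>j_*$. There is exactly one such $j$, so the valuative criteria apply.
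\end{proof}

\subsection{Vanishing of the Euler class}
For a bundle $E$ on $Z$, we write $E^0$, $E^+$ and $E^-$ for its parts of zero, positive and negative $x$-weight, and put $E^{\mv}=E^+\oplus E^-$. Let $Z^\circ\subset Z$ be the open locus where $\Supp Q$ is disjoint from $Y\cup\Supp F'$ in $X$, and let $\iota\colon Z'\hookrightarrow Z$ be its complement.

\begin{lemma}\label{lemma:vanish}
\begin{itemize}
\item[(a)] The class $\ee(T)$ annihilates $G^{\TT}(\mathcal W\setminus(\mathcal W^{\nil}\cup[Z/\Gm]))$.
\item[(b)] The class $\ee(T^0)$ annihilates $G^{\TT}(Z'\setminus Z^{\nil})$.
\end{itemize}
\end{lemma}

\begin{proof}
Both spaces have trivial stabilizers. Passing to an affine model, we may assume they are affine schemes with a $\TT$-action. By d\'evissage, $G^{\TT}$ is spanned by classes $f_*\OO_B$, where for each invariant integral closed subscheme we are free to choose a finite equivariant surjection $f$ from an integral scheme $B$. Indeed, modulo classes of smaller support, $f_*\OO_B$ is the structure sheaf times a nonempty sum of powers of $t$, and such a sum is a unit in our coefficient ring. It is enough to find a nowhere vanishing invariant section of $T$, respectively $T^0$, on a suitable $B$.

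The support of $\coker s$ in $X$ is finite over the base. Take for $B$ a component of a fibre power of this support, chosen so that the points of the generic fibre of $\Supp F\setminus Y$ become equivariant sections $p_1,\dots,p_r\colon B\to X$. By flatness, $\Supp F$ lies in the union of $Y\times B$ and the graphs of the $p_i$. So at every point of $B$, some $p_i$ lies outside $Y$.

Let $\mathscr J$ be the image of the ideal of $Y\times B$ in $\OO_{X\times B}/\mathrm{Ann}\,F$. Its support lies in that of $\coker s$, and is therefore affine. We claim the following. Let $D\subset B$ be an invariant closed subset, at each point of which one of $p_1,\dots,p_j$ lies outside $Y$. Then there is an invariant section $g$ of $\mathscr J$ such that $g(p_1),\dots,g(p_j)$ have no common zero on $D$.

For $j=0$ the set $D$ is empty. For $j>0$, let $D'\subset D$ be the locus where $p_j\in Y\cup\{p_1,\dots,p_{j-1}\}$. By induction we get a section $g'$ for $D'$ and $j-1$. The common zero locus $D''\subset D$ of $g'(p_1),\dots,g'(p_{j-1})$ is disjoint from $D'$. So the graph of $p_j$ over $D''$ is disjoint from $Y\times B$ and from the graphs of $p_1,\dots,p_{j-1}$. By the Chinese remainder theorem and exactness of $\TT$-invariants, we can modify $g'$ so that it equals $1$ on the former graph, without changing its values on the others. This proves the claim.

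Take $j=r$ and $D=B$. Multiplication by $g$ is an endomorphism of $F$ that kills $s$ and is nonzero on every fibre. It induces an invariant section of
\[
T=\mathrm{End}(V)/\mathrm{End}(V_\bullet),
\]
which lies in $T^0$ in case (b). Suppose this section vanishes at a point. By \eqref{endo}, $g$ is there a nonzero multiple of the projector onto a summand $Q$. So the function $g$ is nonzero on $\Supp Q$, while it vanishes on $Y\cup\Supp F'$. The point then lies in $Z^\circ$, which has been excluded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pole}]
The case $N=0$ is trivial. Otherwise, $M_{m,\ell-1}$ and $M_{m,\ell}$ are closed in $\mathbb M$, so the first statement follows from Lemma \ref{lemma:proper}. They are also open in $\mathcal W\setminus[Z/\Gm]$. By Lemma \ref{lemma:vanish}(a), the class $\ee(T)\cdot\alpha$ is supported on the nilpotent locus.
\end{proof}

\subsection{The contribution of a wall}
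Let $\mathcal V=\Spec\Sym(\mathscr I_Z/\mathscr I_Z^2)$ be the normal sheaf of $Z$ in $W$. Embed it equivariantly in a vector bundle $\NN$ on $Z$ with $\NN^0=0$. For a $\Gm$-equivariant class $\gamma$ on $\mathcal V$, put
\[
\loc\gamma=0_{\NN}^!(\gamma)/\ee(\NN).
\]
This is independent of $\NN$, and has Laurent expansions at $x=\infty$ and at $x=0$. We write $\res$ for the coefficient of $x^0$ in the first expansion minus that in the second. For a class on $\mathcal W$, we define $\loc$ by first specializing to $\mathcal V$.

These operations can be performed $\TT$-equivariantly, and they commute with pushforward from invariant closed subspaces. The map $\loc$ is a left inverse to pushforward from $Z$. In particular, $\res\loc$ kills classes supported on $Z$.

\begin{lemma}\label{lemma:residue}
For $\gamma\in G(\mathcal W^{\nil})$ we have
\[
\hh_*(\gamma|_{M_{m,\ell-1}})-\hh_*(\gamma|_{M_{m,\ell}})=\hh_*\res\loc\gamma.
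\]
\end{lemma}

\begin{proof}
Pull $\gamma$ back to $\mathbb M^{\nil}$. By Lemma \ref{lemma:proper}, its equivariant pushforward to $\Chow_d$ is a Laurent polynomial in $x$. By (T2), it equals
\[
\hh_*\frac{\gamma|_{M_{m,\ell-1}}}{1-L^{-1}x}+\hh_*\frac{\gamma|_{M_{m,\ell}}}{1-Lx^{-1}}+\hh_*\loc\gamma.
\]
Now apply $\res$.
\end{proof}

The class $\ee(T^0)$ need not vanish on $Z^\circ$. So a non-equivariant formula for the residue of $\OO^{\vir}$ would not be enough, and we need a finer statement. For a $(\Gm\times\TT)$-equivariant class $\gamma$ on $\mathcal V$ or on $W$, put
\[
r(\gamma)=\res\big(\DD\cdot\ee(T^{\mv})\cdot\loc\gamma\big)\in G^{\TT}(Z).
\]
Put also
\[
\mathcal L=(-1)^k\,\DD\otimes\det\pi_*(Q\otimes K),\qquad
\Delta=\det\pi_*(Q\otimes K)\otimes(\det\pi_*Q)^{-1}t^k.
\]
Both have $x$-weight zero. Let $\OO^{\vir}_Z$ be the class $\OO^{\vir}\boxtimes\OO^{\vir}$ on each piece of \eqref{fixed}.

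\begin{prop}\label{prop:wall}
Let $\alpha$ and $\alpha_Z$ be any $\TT$-equivariant lifts of $\OO^{\vir}|_{\mathcal W}$ and $\OO^{\vir}_Z$. Then
\[
r(\alpha)\equiv\mathcal L\,(1-\Delta^{-1})\,\alpha_Z\quad\text{modulo}\quad\mathcal K=(t-1)\,\iota_*G^{\TT}(Z').
\]
\end{prop}

\begin{proof}
\emph{Step 1: the lifts do not matter.}
The map $(F',Q)\mapsto F'\oplus Q$ to $\mathcal N_m$ is \'etale where $\Supp Q$ is disjoint from $Y\cup\Supp F'$, because sheaves with disjoint supports deform independently. Over $Z^\circ$, therefore, all normal directions come from the flag, and $\mathcal V=T^{\mv}$. So for any class $\gamma$ on $\mathcal V$, the restriction of $\ee(T^{\mv})\loc\gamma$ to $Z^\circ$ is a Laurent polynomial. Hence $r(\gamma)$ is supported on $Z'$. By (T1), the class of $r(\gamma)$ modulo $\mathcal K$ depends only on $\gamma|_{t=1}$.

The invariant section $\det(\phi|_Q)$ trivializes $\Delta$ on $Z^\circ$, so
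\begin{equation}\label{support}
(1-\Delta^{-1})\,G^{\TT}(Z)\subset\iota_*G^{\TT}(Z').
\end{equation}
Thus the right hand side is also independent of the lift, modulo $\mathcal K$.

\smallskip
\emph{Step 2: passing to a chart.}
Fix a piece of \eqref{fixed}, and take the chart used in \eqref{ovir}. The diagonal torus splits as $\mathbf G=\Gm\times\mathbf G'$, where $\Gm$ scales the basis vectors belonging to $Q$, and $\mathbf G'$ fixes the $\ell$-th basis vector. An open subset of $\{v=\sigma=0\}$, taken modulo $\mathbf G'$, is an affine bundle over $W$. The $\Gm$-fixed locus of this subset gives an affine bundle over our piece of $Z$.

By (T1), we may check the congruence after pulling back. Pullback divides $\loc$ by the Euler class of the new moving directions. So Step 1 and the definition of $r$ remain valid, provided that $T^{\mv}$ now denotes the moving part of the relative tangent bundle of $S\to\mathcal M_m$. We keep the names $W$, $Z$, $\mathcal V$, and work $\mathbf G'$-equivariantly without further mention.

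After shrinking $\mathcal U$, we have $W=\{v=\sigma=0\}$ and $Z=W\cap\mathcal U^0$, where $\mathcal U^0$ is the fixed locus. By Lemmas \ref{lemma:obs} and \ref{lemma:indep}, the weight zero part of the chart computes $\OO^{\vir}_Z$. Let $p\colon\NN\to Z$ be the restriction of the normal bundle of $\mathcal U^0\subset\mathcal U$. In $K$-theory,
\begin{equation}\label{normal}
\NN-T^{\mv}=\big(\E+E_1-E_2+E_2^\vee t\big)^{\mv}.
\end{equation}
Write $E=E_1^{\mv}$. The normal derivative of $(v,\sigma)$ is an equivariant map
\[
w\colon\NN\to E\oplus E^\vee t,
\]
whose zero scheme is $\mathcal V$.

\smallskip
\emph{Step 3: specialization.}
For $\zeta\in G(Z)$, define
\[
\psi(\zeta)=(-1)^{\rk E_2^{\mv}}\det E_2^{\mv}\cdot\kk(E,w)(p^*\zeta)\in G^{\Gm}(\mathcal V).
\]
We show that $w$ is isotropic, so that this makes sense, and that $\OO^{\vir}$ specializes to $\psi(\OO_Z^{\vir})$.

Deform $\mathcal U$ to the normal cone of $Z$, with parameter $\epsilon$. The special fibre is $\mathsf C\times_Z\NN$, where $\mathsf C=C_{Z/\mathcal U^0}$. The pair $(v/\epsilon,\sigma/\epsilon)$ is regular on the deformation space, and it is isotropic by flatness. On the special fibre it is the direct sum of the tautological pair for $E_1^0$ on $\mathsf C$ and the pair $w$ on $\NN$. Restricting to the two factors shows that each summand is isotropic. Since $\kk$ commutes with the Gysin map for $\epsilon=0$, the specialization is computed by the tensor product of the two Koszul complexes.

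The grading of $\OO_{\mathsf C}$ turns the first complex into a bounded below complex of $\Z/2$-graded coherent sheaves on $Z$, with bounded cohomology. Filter it by truncations. Its acyclic tail stays acyclic after tensoring with the second complex, since a cocycle can be reduced to zero starting from its top degree component. We may therefore replace the first complex by its cohomology. The same deformation, performed in $\mathcal U^0$, shows that this cohomology represents $\OO^{\vir}_Z$ once the prefactor for $E_2^0$ is included. This proves the assertion.

By Step 1, it remains to show that for every $\zeta\in G^{\TT}(Z)$, some equivariant lift $\widetilde\psi$ of $\psi(\zeta|_{t=1})$ satisfies
\begin{equation}\label{goal}
r(\widetilde\psi)\equiv\mathcal L\,(1-\Delta^{-1})\,\zeta\pmod{\mathcal K}.
\end{equation}

\smallskip
\emph{Step 4: the computation at $t=1$.}
Forgetting supports turns $\kk(E,w)$ into $\ee(E)$. By \eqref{dual} and \eqref{normal}, at $t=1$ we have
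\begin{equation}\label{nonequiv}
\DD\cdot\ee(T^{\mv})\cdot\loc\psi(\zeta)=\DD\cdot\zeta/\ee(\E^{\mv}).
\end{equation}
The leading term at $x=\infty$ is $(-1)^k\DD\det\E^-\cdot\zeta$, and the one at $x=0$ is $(-1)^k\DD\det\E^+\cdot\zeta$. By \eqref{dets}, these are $\mathcal L\zeta$ and $\mathcal L\Delta^{-1}\zeta$, and both have weight zero. So the two sides of \eqref{goal} agree at $t=1$. If $\zeta$ is supported on $Z'$, we choose the lift over $Z'$ and make this computation there. This proves \eqref{goal} for such $\zeta$.

\smallskip
\emph{Step 5: the remaining classes.}
By d\'evissage, we may now assume that $\zeta$ is, up to a line bundle, the pushforward of $\OO_B$. Here $B$ is an equivariant proper modification, which we are free to choose, of an invariant integral closed subscheme meeting $Z^\circ$.

At the generic point of $B$ the kernel of $w$ is $T^{\mv}$. As $\rk\E^{\mv}=0$, formula \eqref{normal} shows that the image has rank $\rk E$. Taking a closure in a Grassmann bundle, we choose $B$ so that this image extends to an invariant subbundle $\Lambda\subset E\oplus E^\vee t$. It is maximal isotropic, so
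\begin{equation}\label{lagr}
\Lambda+\Lambda^\vee t=E+E^\vee t.
\end{equation}

On the total space of $\Lambda$, the tautological isotropic pair vanishes exactly on the zero section. Its Koszul class is an element $\xi\in G^{\Gm}(B)$ satisfying $\ee(\Lambda)\xi=\ee(E)[\OO_B]$. At $t=1$, relation \eqref{lagr} gives $\Lambda-E=\Xi-\Xi^\vee$, where $\Xi=(\Lambda-E)^+$. Since $\ee(\Lambda)$ is not a zero divisor, \eqref{dual} yields $\xi=\pm\det\Xi\cdot[\OO_B]$. Now pull back along $w\colon\NN\to\Lambda$, which is a regular embedding followed by a flat map. We find that $\psi([\OO_B])$ is, up to a sign and a line bundle, the class of the ordinary Koszul complex of the section $w$ of $\Lambda$. This complex and this line bundle are $\TT$-equivariant, and we use them as our lift.

Put $\Theta=\NN-T^{\mv}-\Lambda$. For some equivariant line bundle $\mathcal L_1$ on $B$, we then have
\[
\DD\cdot\ee(T^{\mv})\cdot\loc\widetilde\psi=\pm\mathcal L_1[\OO_B]/\ee(\Theta).
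\]
Each $x$-weight space of $\Theta$ has rank zero, as one sees at the generic point. So the leading terms at $\infty$ and $0$ are $\pm\mathcal L_1\det\Theta^-[\OO_B]$ and $\pm\mathcal L_1\det\Theta^+[\OO_B]$, with the same sign and the same $x$-weight. By \eqref{nonequiv}, this weight is zero, and the first term is congruent to $\mathcal L[\OO_B]$ modulo $t-1$.

The ratio of the two terms can be computed exactly. By \eqref{normal} and \eqref{lagr},
\[
\Theta+\Theta^\vee t=(\E+\E^\vee t)^{\mv}.
\]
Take determinants of the positive parts. Using \eqref{dets}, $\rk\Theta^-=0$ and $\rk\E^-=-k$, we get
\[
\det\Theta^+\otimes(\det\Theta^-)^{-1}=\det\E^+\otimes(\det\E^-)^{-1}t^{-k}=\Delta^{-1}.
\]
Hence $r(\widetilde\psi)$ is $1-\Delta^{-1}$ times a class congruent to $\mathcal L\zeta$ modulo $t-1$. Together with \eqref{support}, this proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wall}]
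The statement about $I_m$ and $P_m$ is in Lemma \ref{lemma:indep}. Let $\alpha$ be a lift of $\OO^{\vir}|_{\mathcal W}$. By Lemma \ref{lemma:vanish}(a),
\[
\ee(T)\cdot\DD\cdot\alpha=\gamma_1+\gamma_2,
\]
with $\gamma_1$ supported on $\mathcal W^{\nil}$ and $\gamma_2$ on $[Z/\Gm]$. The class $\gamma_2$ vanishes on $M_{m,\ell-1}$ and $M_{m,\ell}$, and $\res\loc\gamma_2=0$. So $\hh_*(\ee(T^0)\,r(\alpha))=\hh_*\res\loc\gamma_1$ is regular at $t=1$. Lemma \ref{lemma:residue}, applied to $\gamma_1|_{t=1}$, gives
\[
z_{m,\ell-1}-z_{m,\ell}=\hh_*\big(\ee(T^0)\,r(\alpha)\big)\big|_{t=1}.
\]
By Lemma \ref{lemma:vanish}(b), the functions in $\hh_*(\ee(T^0)\mathcal K)$ vanish at $t=1$. By Proposition \ref{prop:wall}, we may therefore replace $r(\alpha)$ with $\mathcal L(1-\Delta^{-1})\alpha_Z$.

On $M_{m-k,\ell-1}\times H_k$, take $\alpha_Z=\alpha'\boxtimes\alpha_k$, where $\alpha_k$ is a lift of $\OO^{\vir}$ on $H_k$ chosen once and for all. The bundle $T^0$ is the sum of the tangent bundles $T'$ and $T_k$ of the varieties of complete flags in $H^0(F'(a))$ and $H^0(Q(a))$. We also have $\mathcal L=\DD\boxtimes\mathcal L_k$, where $\mathcal L_k$ and $\Delta$ are defined on $H_k$, and $\hh$ factors through the first projection. So this piece contributes
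\[
b_k(t)\cdot\hh_*(\ee(T')\cdot\DD\cdot\alpha'),
\]
where $b_k(t)$ is the pushforward of $\ee(T_k)\mathcal L_k(1-\Delta^{-1})\alpha_k$ from $H_k$ to $\Spec R$. It does not depend on $d$, $m$ or $\ell$. The second factor is regular at $t=1$, with value $z_{m-k,\ell-1}$.

Finally, $b_k(t)$ is regular at $t=1$. This follows by induction on $k$ from the case $d=0$, $m=k$, $\ell=1$: there the sum of all contributions is regular, and it equals $b_k(t)$ plus regular multiples of the $b_j(t)$ with $j<k$. Put $b_k=b_k(1)$. Summing over \eqref{fixed} gives \eqref{recursion}.
\end{proof}

\section{The DT theory of smooth and singular curves}
Let $Y$ be a smooth projective threefold over an algebraically closed field. Let $\mathcal H\subset I_{1-g}$ be the open subscheme of smooth connected curves of genus $g$ and numerical class $\beta$, and let $\Chow^\circ\subset\Chow_d$ be the open set of their cycles. The next formula is the counterpart of the one in \cite{Ric}. The virtual class of $\mathcal H$ takes the place of the value of its Behrend function.

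\begin{corollary}\label{cor:smooth}
In the rational Chow group of $\Chow^\circ$,
\[
\sum_m\hh_*[I_m]^{\vir}q^m=\DDT_0(q)\cdot q^{1-g}(1+q)^{2g-2-K\cdot\beta}\cdot\hh_*[\mathcal H]^{\vir}.
\]
\end{corollary}

\begin{proof}
We compute the stable pair side as in \cite[\S4.2]{PT}. A flat deformation of a line bundle on a smooth curve is locally cyclic, so it is a line bundle on a family of smooth curves. Hence the part $P$ of $P_{1-g+n}$ over $\Chow^\circ$ is the relative Hilbert scheme of $n$ points on the universal curve. The projection $p\colon P\to\mathcal H$ is smooth and projective.

For $F=\OO_C(D)$ we have $\E=R\pi_*F+\RHom(F,\OO)-\RHom(F,F)$ in $K$-theory, and the last term is pulled back from $\mathcal H$. By Serre duality,
\[
\E_P=p^*\E_{\mathcal H}+T_p-\mathscr E,\qquad \mathscr E=(K_C\otimes K^{-1})^{[n]},
\]
where $\mathscr E$ is a tautological bundle of rank $n$. By \cite{Sie}, the virtual class is the component of $c(-\E)\cap c_F$ in the virtual dimension, where $c_F$ is Fulton's canonical class, and the components of lower dimension vanish. Since $c_F(P)=c(T_p)\cap p^*c_F(\mathcal H)$, we get
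\[
[P]^{\vir}=c_n(\mathscr E)\cap p^*[\mathcal H]^{\vir}.
\]
The degree of $c_n(\mathscr E)$ on a fibre $\Sym^nC$ is $\binom{2g-2-K\cdot\beta}{n}$. Now apply Corollary \ref{cor:cycles}.
\end{proof}

We end by showing that \eqref{local} does not extend to all curves on all threefolds. Work over $\C$, with affine coordinates $x,y,z$ centred at a point $o\in\PP^3$. The quadrics $f_1=x^2-y^2$ and $f_2=y^2-z^2$ cut out four lines through $o$. Let $Y$ be the blow-up of $\PP^3$ at six points of each line, all different from $o$. Let $C\subset Y$ be the strict transform of the four lines. Then $\chi(\OO_C)=0$.

\begin{prop}\label{prop:fail}
Formula \eqref{local} fails for $C\subset Y$.
\end{prop}

\begin{proof}
Take a point of $I_m$ or $P_m$ over $[C]$, with $m\leq1$, and a deformation $(F,s)$ of it over an Artin local scheme $B$. Away from at most one point, $F$ is the structure sheaf of a deformation of $C$. Project to $\PP^2$ from a general point of $\PP^3$. The Fitting support of the direct image of $F$ is a family of quartics over $B$, deforming four lines. The deformed curve meets all but at most one of the exceptional divisors transversally, in $B$-points, and these project to constant points. So the family of quartics contains five constant points on each line, and is therefore constant. Using two centres of projection, we see that $F=\OO_{C\times B}$ at the generic points of $C$.

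Neither $\OO_{C\times B}$ nor a deformation of a pure sheaf has embedded points. So a deformed subscheme contains $C\times B$, and a deformed stable pair is supported on $C\times B$. It follows that the fibres over $[C]$ are open and closed in the moduli spaces. For $m=0$ both are reduced points. For $m=1$ they are
\[
\Quot_1(\mathscr I_C)=\Bl_CY\subset I_1,\qquad C\subset P_1,
\]
where the second identification is duality on the Gorenstein curve $C$ \cite[App.~B]{BPS}. Writing $\DDT_{1,C}$ and $\PPT_{1,C}$ for their weighted Euler characteristics, \eqref{local} would give $\DDT_{1,C}=\PPT_{1,C}-\chi(Y)$.

Both schemes are reduced local complete intersections of odd dimension. By the definition in \cite{Beh}, the Behrend function of each is minus the sum of the Euler obstructions of its components. Thus $\PPT_{1,C}=-\chi(C)-3$.

The blow-up has Euler characteristic $\chi(Y)+\chi(C)$. It is singular only along the line $\PP^1$ over $o$, near which its equation is $v_1f_1+v_2f_2=0$. At a point of $\PP^1$ corresponding to a smooth conic, it is locally the product of a line and an $A_1$ surface singularity, so its Euler obstruction is $0$. The three singular conics are permuted transitively by permutations of $x,y,z$, so the Euler obstruction takes a common value $e\in\Z$ at those points. Therefore
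\[
\DDT_{1,C}=-\chi(Y)-\chi(C)+2-3e.
\]
Formula \eqref{local} would force $3e=5$, which is impossible.
\end{proof}

The cycle $[C]$ is isolated in the Chow variety, so Corollary \ref{cor:cycles} applies to it alone. Its virtual counts satisfy the DT/PT correspondence, although its weighted Euler characteristics do not.

\end{document}
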